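\documentclass[12pt]{article}
\usepackage{amsfonts,amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\def\prf{\noindent{\bf Proof. }}
\def\qed{\hfill$\Box$\medskip}
\def\RR{{\mathbb R}}
\def\ZZ{{\mathbb Z}}
\def\P{{\mathsf P}}
\def\E{{\mathsf E}}
\def\cA{\mathcal{A}}
\def\cF{\mathcal{F}}
\def\cG{\mathcal{G}}
\def\eps{\varepsilon}
\def\p{\varphi}
\def\la{\langle}
\def\ra{\rangle}

\begin{document}

\title{The isomorphism problem\\ for the noises of sticky flows.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}
Le Jan and Raimond constructed in \cite{sticky} flows of kernels on the circle, indexed by a stickiness parameter. They proved in \cite{black} that in the Brownian case these flows generate black noises, as Arratia's coalescing flow does \cite{ts}. Howitt and Warren \cite{hw} placed all of them in a larger family, indexed by a drift and a finite measure on $[0,1]$, which also contains the flows carried by the Brownian net \cite{net,sss}. How many different noises are obtained in this way?

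We answer this question for the whole Howitt--Warren family. Theorem \ref{main} says exactly when two of these noises are isomorphic, and when one is contained in another. In particular, the noise of a Brownian sticky flow does not depend on the stickiness, but it determines the length of the circle. It is not contained in the noise of Arratia's flow, and it contains every noise of the family on the same circle. Length behaves like the entropy of a Bernoulli shift: it adds under products and cannot increase under factors. Flows whose particles have jumps are not considered here.

Nonclassical noises have been distinguished before by their spectral sets \cite{ww,ts}, but we know of no earlier classification of the noises above. Our isomorphisms are suggested by the marked Brownian web of Schertzer, Sun and Swart \cite{sss}, and by the theorem of Ellis and Feldheim \cite{ef} that the web can be cut along a line parallel to the time axis. To prove that no other pairs are isomorphic, we compare a path with a nearby copy of itself. This idea goes back to the work of Tsirelson \cite{triple} and Warren \cite{warren} on non-Brownian filtrations.

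\section{Flows, noises and joinings.}
Let $M$ be a finite disjoint union of oriented circles and lines, of total length $|M|\in(0,\infty]$. Paths in $M$ are lifted to $\RR$ whenever we add or compare them. Let $\beta\in\RR$ and let $\nu$ be a finite measure on $[0,1]$. The associated $n$-point motion is the continuous semimartingale such that
\begin{description}
\item[(i)] $d\la X_i,X_j\ra=1_{\{X_i=X_j\}}dt$;
\item[(ii)] as long as a subfamily stays in an interval of $M$, its maximum has drift $\beta+2\sum_{k=0}^{m-2}\int(1-q)^k\nu(dq)$, where $m$ is the number of its members located at the maximum.
\end{description}
On $\RR$ this martingale problem is well posed and defines a compatible family of Feller semigroups (\cite{hw}; this formulation is from \cite{sss}). The problem is local, so the same holds on $M$. By \cite{ljr} we get a flow of kernels $K$, which we call the flow $(M,\beta,\nu)$.

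For $\nu=0$, $K$ is a coalescing flow of maps, which we call a {\em web}. The Brownian sticky flow of parameter $\tau\in(0,1)$ of \cite{sticky} has $\beta=0$ and $\nu$ equal to a constant times $\frac{1-\tau}{\tau}\,dq$; see \cite{lemaire,hw}.

The noise of $K$ consists of the time shifts and of the $\sigma$-fields $\cF_{s,t}$ generated by $(K_{u,v},\ s\le u\le v\le t)$. A {\em joining} of countably many flows is a realization of them on one probability space, with jointly stationary and jointly independent increments.

\begin{definition}
The noise of $K'$ is a factor of the noise of $K$ if there is a joining in which $\cF'_{s,t}\subset\cF_{s,t}$ for all $s\le t$. The two noises are isomorphic if there is a joining in which $\cF'_{s,t}=\cF_{s,t}$ for all $s\le t$.
\end{definition}
These are the usual notions for noises indexed by time \cite{ts}. No compatibility with the space variable is required.

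Set
$$\Pi(dq)=1_{(0,1)}(q)\frac{\nu(dq)}{q(1-q)},\qquad \beta^\circ=\beta-2\nu(\{0\})+2\nu(\{1\}).$$
A {\em morphism} from $(\beta,\nu)$ to $(\beta',\nu')$ is a Borel map $\p:(0,1)\to[0,1]$ such that $\int|\p(q)-q|\,\Pi(dq)<\infty$ and
$$(\p_*\Pi)|_{(0,1)}=\Pi',\qquad \beta'^\circ=\beta^\circ+2\int(\p(q)-q)\,\Pi(dq).$$
It is {\em invertible} if it is an isomorphism mod $0$ from $((0,1),\Pi)$ onto $((0,1),\Pi')$. Its inverse is then a morphism. Reversing the orientation of $M$ replaces $(\beta,\nu)$ by its {\em mirror image} $(-\beta,\check\nu)$, where $\check\nu$ is the image of $\nu$ under $q\mapsto1-q$. This does not change the noise.

\begin{theorem}\label{main}
Let $K$ and $K'$ be the flows $(M,\beta,\nu)$ and $(M',\beta',\nu')$.
\begin{description}
\item[(i)] The noise of $K'$ is a factor of the noise of $K$ if and only if $|M'|\le|M|$ and there is a morphism from $(\beta,\nu)$, or from its mirror image, to $(\beta',\nu')$.
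\item[(ii)] The two noises are isomorphic if and only if $|M'|=|M|$ and there is such a morphism which is invertible.
\end{description}
\end{theorem}
Sufficiency is proved in section 2 and necessity in sections 3 to 5. We first collect some elementary facts.

For a particle $X$ started at $x$, set
$$F_t(x,y)=\P[X_t-x>y\,|\,K],\qquad \xi_t(x)=t^{-1/2}\,\E[X_t-x-\beta t\,|\,K].$$
In a joining, particles moved by the various flows, and conditionally independent given the flows, form a Feller process. For two joined flows, let
$$c(x,x')=\lim_{t\to0}\E[\xi_t(x)\xi'_t(x')],$$
with $c=0$ where the limit does not exist. The expectation equals $t^{-1}\E_{x,x'}\la X,X'\ra_t$. Since the bracket is Lipschitz in time, the Markov property and Lebesgue's differentiation theorem give
\begin{equation}\label{bracket} d\la X,X'\ra=c(X,X')\,dt.\end{equation}
For two flows on the same space, the Cauchy--Schwarz inequality on $\{|y|\le t^{1/3}\}$ and a Gaussian bound elsewhere show that
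\begin{equation}\label{xi}
\int\E(F_t-F'_t)^2(x,y)\,dy=O(t)\quad\Longrightarrow\quad \|\xi_t(x)-\xi'_t(x)\|_2\to0.
\end{equation}

\begin{lemma}\label{mart}
Let $Y_s=D_s+bs$, where $D$ is a continuous martingale with $D_0=0$, $\la D\ra_t\le4t$ and $b^2t\le1$. There is an absolute constant $C$ such that, for $s\le t$,
$$\E|Y_s|\le3\,\E|Y_t|,\qquad \E Y_s^2\le C\sqrt t\,\E|Y_t|,\qquad \E|Y_t|\le C\,\E[|Y_t|\wedge\sqrt t].$$
\end{lemma}
\prf We have $|b|t\le\E|Y_t|$ and $\E|D_t|\le2\E|Y_t|$, which gives the first bound. Stopping $D$ at $\pm\sqrt u$ gives $\P[\la D\ra_t>u]\le2\E|D_t|/\sqrt u$. Integrating over $u\le4t$ gives the second bound. That bound implies $\E[|Y_t|;|Y_t|>2C\sqrt t]\le\frac12\E|Y_t|$, and the third follows. \qed

Two particles of the same flow, started at the same point, satisfy $\E|X_1(t)-X_2(t)|\le4\nu([0,1])t$. By the lemma they are apart for an expected time $o(t)$ before $t$. Hence $c(x,x')=1_{\{x=x'\}}$ when $K'=K$, and $\E|X_1(t)-X_2(t)|=4\nu([0,1])t+o(t)$.

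\section{Construction of factors.}
\begin{lemma}\label{meas}
Let $(\cG_{s,t})$ be a subnoise of a joining which contains the flow $K'$. Suppose that, for some locally finite set $Z\subset M'$,
$$t^{-1}\int\E\big[{\rm Var}(F'_t(x,y)\,|\,\cG_{0,t})\big]\,dy\longrightarrow0\qquad(t\to0),$$
locally uniformly in $x\in M'\setminus Z$. Then $\cF'_{s,t}\subset\cG_{s,t}$.
\end{lemma}
\prf Let $K''$ be a copy of $K'$, conditionally independent of it given the subnoise. This defines a joining. We show that $(X',X'')$ solves the two-point martingale problem of $K'$. It then follows that $\E(K'_{s,t}g(x)-K''_{s,t}g(x))^2=0$ for all bounded continuous $g$, which is the claim.

By assumption, $\int\E(F'_t-F''_t)^2dy=o(t)$ off $Z$. So (\ref{bracket}) and (\ref{xi}) give $d\la X',X''\ra=1_{\{X'=X''\}}dt$. Let $L$ be the local time of the pair on the diagonal, normalized as the increasing part of $|X'-X''|$, and let $\kappa=4\nu'([0,1])$. It remains to prove that $dL=\kappa1_{\{X'=X''\}}dt$.

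Starting from $(x,x)$ we have, locally uniformly in $x\notin Z$,
\begin{align*}
\E|X'_\delta-X''_\delta|&=\int\E\big[F'_\delta(1-F'_\delta)+F''_\delta(1-F''_\delta)+(F'_\delta-F''_\delta)^2\big]dy\\
&=\kappa\delta+o(\delta).
\end{align*}
Cover the closed set $\{s:X'_s=X''_s\}$ by the intervals $[T_k,T_k+\delta]$, where $T_{k+1}$ is its first point after $T_k+\delta$. Apply the strong Markov property and let $\delta\to0$. For $\chi$ continuous with compact support in $M'\setminus Z$, and for every starting point, we get
$$\E\int_0^t\chi(X')\,dL=\kappa\,\E\int_0^t\chi(X')1_{\{X'=X''\}}ds.$$
These two continuous additive functionals are therefore equal.

Finally we check that $dL$ does not charge $\{X'=z\}$, for $z\in Z$. Near $(z,z)$, use the coordinates $V=(u,v)$, with $u=\frac12(X'+X'')-z$ and $v=X'-X''$, and stop on leaving a small neighbourhood. It\^o's formula for the convex functions $(|V|^2+\eps^2)^{1/2}$ shows that
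$$\E\int_0^t1_{\{v\ne0\}}|V|^{-1}ds<\infty.$$
Now apply the It\^o--Tanaka formula to $|v|\chi(V/\eps)$, where $\chi\ge0$ is smooth, supported in the unit disc, and $\chi(0)=1$. It gives
$$\E\int_0^t1_{\{u=0\}}dL\le C\eps+C\,\E\int_0^t1_{\{v\ne0,\ |V|\le\eps\}}|V|^{-1}ds,$$
and the right side tends to $0$ with $\eps$. \qed

Let $K^0=K$ be the flow $(M,\beta,\nu)$, and let $\p_0$ and $f_0$ be the identity maps. For $i\ge1$, let $\p_i$ be a morphism from $(\beta,\nu)$ to $(\beta_i,\nu_i)$. Let $f_i:M_i\setminus Z_i\to M$ be an injective, orientation preserving local isometry, with $Z_i$ locally finite.

\begin{lemma}\label{poly}
There is a joining of $K$ with flows $K^i$ of parameters $(M_i,\beta_i,\nu_i)$ which has the following property. Let $P$ be a polynomial in $r+1$ variables which vanishes at $(0,\dots,0)$ and at $(1,\dots,1)$, and let $f_i(x_i)=x_0$ for $i\le r$. Then, locally uniformly in these points, as $t\to0$,
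\begin{equation}\label{P}
t^{-1}\int\E\big[P(F^0_t(x_0,y),\dots,F^r_t(x_r,y))^2\big]dy\to2\int P(\p_0,\dots,\p_r)^2\,d\Pi.
\end{equation}
Moreover $F^i\le F^j$ if $K^i$ and $K^j$ are webs with $f_i=f_j$ and $\p_i\le\p_j$.
\end{lemma}
\prf We use the approximation theorem of \cite{hw} (see also \cite{sss}). Walkers on a lattice of mesh $2\eps$ make steps $\pm\eps$ in time $\eps^2$. They go to the right with a probability $\omega$, read from an i.i.d.\ family indexed by the space-time sites. If $\eps^{-1}\E[2\omega-1]\to\beta$ and $\eps^{-1}q(1-q)\P[\omega\in dq]$ converges weakly to $\nu$, their $n$-point motions converge to those associated with $(\beta,\nu)$. On a circle we adjust the mesh by a factor $1+O(\eps)$.

Give the space-time sites of $M$ independent labels $\lambda\in[0,1]$. On $(0,1)$, the law of $\lambda$ is the restriction of $\eps\Pi$ to $[a_\eps,1-a_\eps]$, where $a_\eps\to0$ so slowly that its mass tends to $0$. The remaining mass is shared between $0$ and $1$ so that $\E[2\lambda-1]=\eps\beta^\circ$. Carry the labels to $M_i$ by a lattice approximation of $f_i$, using fresh labels at the sites next to $Z_i$. Put
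$$\omega^i=\p_i(\lambda)\ \hbox{ if }0<\lambda<1,$$
$$\omega^i=2\eps\nu_i(\{0\})\ \hbox{ if }\lambda=0,\qquad \omega^i=1-2\eps\nu_i(\{1\})\ \hbox{ if }\lambda=1.$$
By the definition of a morphism, $\omega^i$ approximates $K^i$. Along a subsequence, the kernels at rational times and at a countable dense set of points converge jointly in law. The limit extends by continuity to a joining, in which the last assertion holds.

Start $m_i$ walkers of type $i$ at corresponding sites, for each $i\le r$. Up to an exponentially small error we may identify the spaces near these sites. Walkers cannot exchange their order in one step. So, when they are all together, their maximum has drift
$$\eps^{-1}\E\Big[1-2\prod_i(1-\omega^i)^{m_i}\Big].$$
This is bounded in $\eps$, and the same holds for every subfamily. The difference $V$ of two walkers thus satisfies $\E|V_t|\le Ct$ and $\E V_t^4\le Ct^2$, whence $\E V_t^2\le Ct^{4/3}$. The expected time during which the walkers are not all together is therefore $O(t^{4/3})$. So their expected maximal displacement is $t$ times the above drift, up to $O(t^{4/3})$.

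Write $P^2(q)=\sum_mc_m\big(1-\prod_i(1-q_i)^{m_i}\big)$, where $\sum_mc_m=0$. The integral on the left of (\ref{P}) is the corresponding combination of expected maxima. Thus it equals $2t\lim_\eps\eps^{-1}\E[P(\omega)^2]+O(t^{4/3})$. The labels $0$ and $1$ contribute $O(\eps^2)$ to $\E[P(\omega)^2]$, and (\ref{P}) follows. \qed

\noindent{\bf Proof of sufficiency in theorem \ref{main}.} Let $\p$ be the morphism. Cut $M'$ into intervals along a locally finite set and place them disjointly in $M$. If $|M'|=|M|$, do this so as to cover $M$ up to a locally finite set. Join $K$ and $K'$ by lemma \ref{poly}.

There are polynomials $Q$, with $Q(0)=0$ and $Q(1)=1$, for which $\int(\p-Q)^2d\Pi$ is arbitrarily small. By (\ref{P}) with $P=q_1-Q(q_0)$, lemma \ref{meas} applies with $\cG=\cF$. In case (ii) the same argument applies to $\p^{-1}$, in the same joining. \qed

We now describe the webs contained in the noise of $K$. Let $\cA$ be the space of Borel sets $A\subset(0,1)$, modulo $\Pi$-null sets, such that $\Pi(A\triangle[\frac12,1))<\infty$. It is complete for the distance $2\Pi(A\triangle B)$. For $A\in\cA$, the map $1_A$ is a morphism to $(\beta(A),0)$, where
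$$\beta(A)=\beta^\circ+2\int(1_A(q)-q)\,\Pi(dq).$$
Let $\cA_c\subset\cA$ consist of the finite unions of rational intervals $[a,b)\subset(0,1)$, one of which has $b=1$. It is countable and dense. The preceding proof realizes in the noise of $K$ a web $W^A$ on $M$, with drift $\beta(A)$, for each $A\in\cA_c$.

Conversely, the {\em threshold webs} $W^{[a,1)}$ generate the noise of $K$. Indeed, the function $q$ can be approximated in $L^2(\Pi)$ by convex combinations of the $1_{[a,1)}$, so (\ref{P}) and lemma \ref{meas} apply again.

The paths $X^A$ of these webs have the following properties.
\begin{description}
\item[(W1)] Two paths of one web do not cross, so their mean distance is constant.
\item[(W2)] From a common starting point, $\E|X^A_t-X^B_t|=2\Pi(A\triangle B)t+o(t)$. If $A\subset B$, then $X^A\le X^B$.
\item[(W3)] $\|\xi^A_t(x)-\xi^B_t(x)\|_2\to0$, and $d\la X^A,X^B\ra=1_{\{X^A=X^B\}}dt$.
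\item[(W4)] If $A\subset B$ and $U=X^B-X^A$ starts from $U_0=o(\sqrt t)$, then $\P[U_t\ne0]\to0$ as $t\to0$.
\end{description}
Here (W2) and (W3) come from lemma \ref{poly}, (\ref{xi}) and (\ref{bracket}). In (W4) we may take $U_0=0$, by coalescence in $W^B$. Then $\P[U_t>0]$ is nondecreasing in $t$ by (W1), and $\E\la U\ra_{2t}=o(t)$.

\section{The map induced by a factor.}
From now on $K$ and $K'$ are joined, with $\cF'_{s,t}\subset\cF_{s,t}$. In this section and the next we fix one of the webs $W'^{A'}$, $A'\in\cA'_c$, and let $X'$ be a path of it started at time $0$. A {\em system} is a finite family $X=(X_1,\dots,X_n)$ of paths of threshold webs of $K$, started at given points and at given nonnegative times.

By (W3), the function $c$ on $M\times M'$ is the same for all pairs made of a web of $K$ and a web of $K'$. For distinct $x$, the variables $\xi_t(x)$ are asymptotically orthonormal. Bessel's inequality gives $\sum_xc(x,x')^2\le1$, and likewise $\sum_{x'}c(x,x')^2\le1$. So $\{c\ne0\}$ is Lebesgue null.

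By Krylov's estimate \cite[chapter 2]{krylov}, an It\^o process with bounded coefficients spends no time in a null set while its diffusion matrix is nondegenerate. Hence $c(X_i,X')\in\{0,\pm1\}$ at almost all times. The set $\{|c|=1\}$ is the graph of a Borel injection $f$ from a subset of $M'$ to $M$. Writing $\sigma(x')=c(f(x'),x')=\pm1$, we obtain
\begin{equation}\label{ride} d\la X_i,X'\ra=\sigma(X')1_{\{X_i=f(X')\}}dt.\end{equation}
We say that $X'$ {\em rides} on $X_i$ when $X_i=f(X')$. If a pair starts from $(f(x'),x')$, then by the definition of $c$ it rides, with the sign $\sigma(x')$, during a fraction of $[0,t]$ whose mean tends to $1$ as $t\to0$. In particular
\begin{equation}\label{first}
\E\sup_{s\le t}\big|\sigma(x')(X'_s-x')-(X_i(s)-f(x'))\big|=o(\sqrt t).
\end{equation}

\begin{lemma}\label{copy}
Let $X''$ be a copy of $X'$, conditionally independent of it given the system $X$. In the filtration of $(X,X',X'')$, the pairs $(X,X')$ and $(X,X'')$ are Markov, and $D=X'-X''$ is a martingale with
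$$d\la D\ra\ge2\cdot1_{\{X'\ \mbox{\scriptsize rides on no }X_i\}}\,dt.$$
\end{lemma}
\prf The process $X$ is Markov in the filtration of the noise. So the conditional law of $X'_{[0,t]}$ given $X$ depends only on $X_{[0,t]}$. This gives the Markov and martingale properties.

Let $N$ be a continuous martingale of the noise, with $N_0=0$ and $d\la N\ra\le C\,dt$, orthogonal to all the $X_i$. We claim that $\E[N_t\,|\,X]=0$. Let $H$ be a bounded Lipschitz function of the values of $X$ at finitely many times, and let $H_t=\E[H|\cF_{0,t}]$. By (W1), for $t$ outside a finite set and small $\delta$,
$$\E[(H_{t+\delta}-H_t)(N_{t+\delta}-N_t)|\cF_{0,t}]=\E[(h(X_{t+\delta})-h(X_t))(N_{t+\delta}-N_t)|\cF_{0,t}],$$
where $h$ is $\cF_{0,t}$-measurable with bounded Lipschitz constant. This quantity is uniformly $O(\delta)$.

Replace the paths which coincide at time $t$ by one of them. The error in $X_{t+\delta}$ is $o(\sqrt\delta)$ in $L^2$. The remaining paths are independent Brownian motions with drift until they meet, which is exponentially unlikely before $t+\delta$. By It\^o's representation and the orthogonality of $N$, the quantity is a.s.\ $o(\delta)$. Thus $\E[H_tN_t]$ is constant, which proves the claim.

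Now let $N$ be the integral, against the martingale part of $X'$, of the indicator that $X'$ does not ride. For $s<t$, let $G'$ and $G''$ be bounded functionals of $(X,X')$ and of $(X,X'')$ up to time $s$. The claim gives $\E[G'(N_t-N_s)|X]=0$. By conditional independence, $G'(N_t-N_s)$ is orthogonal to $G''$ times the martingale increment of $X''$ over $[s,t]$. Hence $\la N,X''\ra=0$, and the inequality follows. \qed

\begin{proposition}\label{length}
The map $f$ is defined almost everywhere and preserves Lebesgue measure. In particular $|M'|\le|M|$.
\end{proposition}
\prf Let the system increase so as to generate $\cF_{0,2}$. Then $\E D_2^2\to0$. By lemma \ref{copy}, for almost every $s\le2$, $X'_s$ a.s.\ rides on one of these countably many paths. So $f$ is defined almost everywhere.

The mean of the laws of $X'_s$, $s\le t$, has density at least a constant times $t^{-1/2}$ on $[x'-\sqrt t,x'+\sqrt t]$. Thus (\ref{first}) shows that $f$ has approximate derivative $\sigma(x')$ at each point $x'$ of its domain. By \cite[3.1.8]{federer}, this domain is a countable union of measurable sets on which $f$ is Lipschitz. Since $f$ is injective and $|\sigma|=1$, the area formula concludes the proof. \qed

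Drifts and splitting rates only appear at the next order, so we need more than differentiability. Set $A_0=[\frac12,1)$. Let $p_t(y)$ be the expected fraction of $[0,t]$ during which $X'$ does not ride on $X^{A_0}$, when the pair starts from $(f(y),y)$. Let $e_{x'}(z)\in[0,\infty]$ be the distance in $M$ between $f(z)$ and $f(x')+\sigma(x')(z-x')$. We call $x'$ {\em regular} if
\begin{equation}\label{reg}
p_t(x')=O(\sqrt t)\qquad\hbox{and}\qquad\int_{|z-x'|\le R}(e_{x'}(z)\wedge R)\,dz=o(R^3)
\end{equation}
as $t\to0$ and $R\to0$.

\begin{proposition}
Almost every point of $M'$ is regular.
\end{proposition}
\prf Suppose that $\sup_{t\le1}p_t/\sqrt t=\infty$ on a set $B$ of positive measure. Apply lemma \ref{copy} to the single path $X^{A_0}$, starting from $(f(y),y)$ for a density point $y\in B$. Let $\Lambda$ be the set of times $s\le1$ at which $D_s=0$, $X'$ rides and $X'_s\in B$. It occupies most of $[0,t]$ for small $t$, so $\E|\Lambda|>0$.

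Given $N$, choose measurably $t(y)\le1$ with $p_{t(y)}(y)\ge N\sqrt{t(y)}$ on $B$. By lemmas \ref{mart} and \ref{copy}, given the past at a time $s\in\Lambda$, the mean increase of $|D|$ over $[s,s+t(X'_s)]$ is at least $Nt(X'_s)/C$.

Scan a time grid of step $h$ with a uniform random offset. Select this interval at each grid point $s\in\Lambda$ which satisfies $t(X'_s)\ge h$ and is not yet covered. An interval of length $t\ge h$ contains at most $2t/h$ grid points. Since $|D|$ is a submartingale, letting $h\to0$ gives $N\,\E|\Lambda|\le2C\,\E|D_2|$. This is absurd for large $N$. Hence the sets
$$B_N=\{y:\ p_t(y)\le N\sqrt t\ \hbox{ for all }t\le1\},\qquad N\ge1,$$
cover almost all of $M'$.

We need two more estimates. First, take $y_1,y_2$ with $d(y_1,y_2)\le3r$, and run the two pairs started from $(f(y_i),y_i)$. At a time when both pairs ride, the two paths in $M'$ have coalesced if and only if the two paths in $M$ have. Two paths of a web at initial distance $d$ are apart for an expected fraction $H(d/r)$ of $[0,r^2]$, up to an exponentially small error, where $H(x)=\int_0^1{\rm erf}(x/2\sqrt s)\,ds$. Since $H'$ is bounded below on bounded sets, we get for small $r$
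\begin{equation}\label{dist}
\big|d(f(y_1),f(y_2))-d(y_1,y_2)\big|\wedge r\le Cr\big(p_{r^2}(y_1)+p_{r^2}(y_2)+r\big).
\end{equation}
Second, the Markov property at the times in $[r^2/2,r^2]$ gives
\begin{equation}\label{aver}
\int_{|z-y|\le2r}p_{r^2}(z)\,dz\le Cr\,p_{2r^2}(y).
\end{equation}

Let $x'\in B_N$ be a density point of $B_N$, fix an integer $m$, and put $r=R/m$. For small $R$ there are points $y_k\in B_N$ within $r/10$ of $x'+kr$, for $|k|\le m+1$, with $y_0=x'$. By (\ref{dist}), $f$ preserves the distances within each triple $y_k,y_{k+1},y_{k+2}$ up to $CNr^2$. Hence, for one sign $\tilde\sigma$ and all $k$,
$$|f(y_k)-f(x')-\tilde\sigma(y_k-x')|\le CNmr^2.$$
For $z\in[y_k,y_{k+1}]$, applying (\ref{dist}) to $z$ and each endpoint gives
$$|f(z)-f(y_k)-\tilde\sigma(z-y_k)|\wedge R\le CR\,(p_{r^2}(z)+Nr).$$
Integrate, using (\ref{aver}), and sum over $k$. The integral in (\ref{reg}), with $\tilde\sigma$ in place of $\sigma(x')$, is at most $CNR^3/m$. For small $R$ we have $\tilde\sigma=\sigma(x')$, by approximate differentiability. Since $m$ is arbitrary, $x'$ is regular. \qed

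\section{Identification of the webs.}
We now show that the web $W'^{A'}$ is locally close to a web $W^A$. Start $X'$ at $x'$ and $X^A$ at $f(x')$, and set
$$\Delta_\delta(x';A',A)=\delta^{-1}\,\E\big|\sigma(x')(X'_\delta-x')-(X^A_\delta-f(x'))\big|.$$

\begin{proposition}\label{key}
Let $J\subset M'$ have finite measure, and let $\eta>0$. There is a finite set $\cA_0\subset\cA_c$ such that, for all small $\delta$,
$$\big|\{x'\in J:\ \min_{A\in\cA_0}\Delta_\delta(x';A',A)>\eta\}\big|\le\eta.$$
\end{proposition}

The proof has two parts. Measurability forces a short step of $X'$ to be almost a function of the endpoints of a finite system. When the paths on which $X'$ rides separate, such a function must follow a fixed rule.

For a state $z=(x_1,\dots,x_n;x')$ of $(X,X')$, put
$$d_\delta(z)=\inf_h\E_z|X'_\delta-h(X_\delta)|,$$
the infimum being over Borel functions $h$.

\begin{lemma}\label{mesh}
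For every starting point of $X'$ and every $\eta>0$, there is a system such that
$$\limsup_{\delta\to0}\int_0^1\P\big[X'\hbox{ does not ride at time }s,\hbox{ or }d_\delta(X_s,X'_s)>\eta\delta\big]ds\le\eta.$$
\end{lemma}
\prf Observe the system only at the times $0$, $2$ and $(u+\delta\ZZ)\cap[0,2]$. Let $X''$ be a copy of $X'$, conditionally independent of it given these observations, and let $D=X'-X''$. Since $X$ is itself Markov, $(X,X',X'')$ is a Markov chain along the observation times. In each step, $X'$ and $X''$ are conditionally independent given the old state and the new value of $X$. So $D$ is a martingale. When $D_s=0$, the mean increase of $|D|$ in the next step is at least $d_\delta(X_s,X'_s)$; here we discard the finitely many steps in which a path starts. Summing, and averaging over $u\in[0,\delta]$, we get
\begin{equation}\label{sum}
\delta^{-1}\int_0^1\E\big[1_{\{D_s=0\}}d_\delta(X_s,X'_s)\big]ds\le\sup_u\E|D_2|.
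\end{equation}
In the integral, $D_s$ refers to the grid through $s$, and a set of times of measure $O(\delta)$ is omitted.

Let $\delta\to0$, and then let the system increase so as to generate $\cF_{0,2}$. The paths are continuous, so in this limit every $\cF_{0,2}$-measurable variable is approximated by functions of the observations, uniformly in $u$. Thus the right side of (\ref{sum}) tends to $0$.

Moreover, for almost every $s$, we have $X'_s=f^{-1}(X_i(s))$ for some random index $i$. This index and the lift of $X'_s$ are discrete $\cF_{0,2}$-measurable variables. So the observations on the grid through $s$ predict $X'_s$ exactly, with probability tending to $1$. Therefore the probability that $X'$ rides at time $s$ and $D_s=0$ tends to $1$. We conclude by Markov's inequality. \qed

The next lemma describes the limit of a pair of paths which separate. Fix $a\in[\frac14,\frac12]$ and an integer $p\ge0$. For $r\in[0,a]$, let $(\zeta^r_t)_{r\le t\le1}$ be the process in $[0,\infty)\times\RR\times\RR^p$ with the following three independent components:
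\begin{itemize}
\item $\sqrt2$ times a Bessel process of dimension $3$, started from $0$ at time $r$;
\item a Brownian motion with variance $\frac12$ per unit time, of law $N(0,r)$ at time $r$;
\item a standard Brownian motion in $\RR^p$, of law $N(0,rI)$ at time $r$.
\end{itemize}
Let $Q$ be its transition kernel from time $a$ to time $1$, and let $\mu=\int_0^a{\rm law}(\zeta^r_a)\,dr$. We write $\|\cdot\|$ for the total mass of a measure.

\begin{lemma}\label{overlap}
There is an absolute constant $C$ such that, for any positive measures with $\mu^++\mu^-=\mu$,
$$\min(\|\mu^+\|,\|\mu^-\|)\le C\,\|\mu^+Q\wedge\mu^-Q\|.$$
\end{lemma}
\prf Let $\psi$ be the indicator of the set where $\mu^+Q$ has the larger density. Then
$$w:=\|\mu^+Q\wedge\mu^-Q\|=\int(1-Q\psi)\,d\mu^++\int Q\psi\,d\mu^-\ge\int Q\psi(1-Q\psi)\,d\mu.$$
Put $m_r=\E\psi(\zeta^r_1)$. Represent the Bessel process as the norm of a Brownian motion in $\RR^3$. The states at times $a$ and $1$ then form independent Gaussian pairs, with squared correlations at most $2/3$. The Hermite expansion gives ${\rm Var}\,Q\psi(\zeta^r_a)\le\frac23m_r(1-m_r)$. Hence
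$$\int_0^am_r(1-m_r)\,dr\le3w.$$

The law of the third component of $\zeta_1^r$ does not depend on $r$. So the laws of the $\zeta^r_1$, $r\le\frac12$, have a common part of mass $c_0>0$ independent of $p$. Thus $(1-m_r)+m_{r'}\ge c_0$, and
$$c_0\,m_r(1-m_{r'})\le m_r(1-m_r)+m_{r'}(1-m_{r'}).$$
The mean $\bar m$ of $m_r$ over $[0,a]$ therefore satisfies $\bar m(1-\bar m)\le Cw$. Finally, $\|\mu^+\|\le w+a\bar m$ and $\|\mu^-\|\le w+a(1-\bar m)$. \qed

\begin{lemma}\label{rule}
For each regular $x'$ there is a constant $C(x')$, which does not depend on the system, with the following property. Fix a system, and let $\cA_0$ be the finite set of members of $\cA_c$ in the ring generated by $A_0$ and the sets $[a,1)$ used in the system. Let $z$ be a state in which $X'$ is at $x'$ and rides. If $d_\delta(z)\le\eta\delta$ along a sequence $\delta\to0$, with $\eta\le1$, then along this sequence
$$\limsup\ \min_{A\in\cA_0}\Delta_{\delta/4}(x';A',A)\le C(x')\sqrt\eta.$$
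\end{lemma}
\prf We may pass to subsequences freely. Adding paths can only decrease $d_\delta$. So we may assume that the paths located at $f(x')$ belong to the webs $A_1\subset\dots\subset A_m$, this list being made of $A_0$ and of all the sets used in the system. Let $Y_1\le\dots\le Y_m$ be their displacements, and let $Y'=\sigma(x')(X'-x')$. The gap $U_k=Y_{k+1}-Y_k$ has constant drift $\theta_k=2\Pi(A_{k+1}\setminus A_k)$.

The other paths start in $p$ further groups, which are ordered in the same way. Let $Z\in\RR^p$ record the displacement of one path of each of these groups. We ignore the exponentially unlikely event that two groups come close, or that a path winds around a circle, before time $\delta$. Choose $h=h_\delta$ with $\E|Y'(\delta)-h(X_\delta)|\le2\eta\delta$.

\medskip\noindent{\em Step 1: $Y'$ is close to one of the $Y_j$.} In lemma \ref{copy} we have $\E|D_\delta|\le4\eta\delta$. By lemma \ref{mart}, the expected time before $\delta$ during which $X'$ does not ride is at most $C\eta\delta^{3/2}$. Choose $s\in[\delta/4,\delta/2]$ at which the probability of not riding is at most $C\eta\sqrt\delta$, and assume that $s/\delta\to a$.

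Let $j$ be an index which minimizes $|Y'(s)-Y_j(s)|$, and let $\rho$ be the minimum. By (\ref{reg}),
$$\E[e_{x'}(X'_t)\wedge\sqrt\delta]=o(\delta),\qquad \delta/4\le t\le2\delta.$$
If $X'$ rides on a path of another group, then $e_{x'}(X'_s)\ge\sqrt\delta$. If it rides on one of the $Y_i$, then $\rho\le e_{x'}(X'_s)$. Therefore
$$\E[\rho\wedge\sqrt\delta]\le(C\eta+o(1))\delta.$$

In the same way, the first bound in (\ref{reg}) gives $t\in[\delta,2\delta]$ with $\E[|Y'-Y^{A_0}|(t)\wedge\sqrt\delta]\le C(x')\delta$, where $Y^{A}$ denotes the displacement of $X^A$ from $f(x')$. By lemma \ref{mart},
$$\E\rho^2\le\E(Y'-Y^{A_0})^2(s)\le C(x')\delta^{3/2}.$$
The Cauchy--Schwarz inequality on $\{\rho>\sqrt\delta\}$ now yields
\begin{equation}\label{rho}\E\rho\le(C(x')\sqrt\eta+o(1))\,\delta.\end{equation}

\noindent{\em Step 2: the law of a separation.} Two distinct gaps $U,U'$ between consecutive paths of the groups satisfy $d\la U,U'\ra\le0$, by (W3). So
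\begin{equation}\label{two}\E[U(s)U'(s)]=O(\delta^2).\end{equation}
Put $\Xi^k=\delta^{-1/2}(U_k,\frac12(Y_k+Y_{k+1}),Z)$. We claim that
\begin{equation}\label{weak}
\delta^{-1}\E[U_k(s);\ \Xi^k_s\in\cdot\,]\longrightarrow\theta_k\mu\qquad\hbox{weakly}.
\end{equation}
Let $g(r,\cdot)$ solve the backward equation of $\zeta$, with bounded derivatives and terminal data at time $s/\delta$. Apply It\^o's formula to $U_k(t)g(t/\delta,\Xi^k_t)$. The second order terms cancel the time derivative when $U_k>0$, and all these terms vanish when $U_k=0$. Since $\E U_k(t)=\theta_kt$, we obtain
$$\E[U_k(s)g(s/\delta,\Xi^k_s)]=\theta_k\int_0^s\E g(t/\delta,\Xi^k_t)\,dt+O(\delta^{3/2}).$$
As $\Xi^k_{r\delta}$ converges in law to $\zeta^r_r$, this proves (\ref{weak}).

Let $\mu_k^+$ and $\mu_k^-$ be weak limits of the parts of the measure in (\ref{weak}) on which $j>k$ and $j\le k$ respectively. Their sum is $\theta_k\mu$.

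\medskip\noindent{\em Step 3: the side chosen by $Y'$ persists.} Fix $R$. Suppose that $Y'$ and some $Y_i$ are restarted from values $y',y\in[-R\sqrt\delta,R\sqrt\delta]$. Then, uniformly in these values and in $t\le\delta$,
\begin{equation}\label{persist}\E|Y'(t)-Y_i(t)|\le|y'-y|+o(\sqrt\delta).\end{equation}
Indeed, apply (\ref{first}) on $[0,2\delta]$ and the Markov property at time $\delta$. Since $Y_i(\delta)$ is Gaussian, each $(y,y)$ is within $o(\sqrt\delta)$ of a starting point for which the left side is $o(\sqrt\delta)$. Then use (W1) for both webs.

Let $E_k$ be the event that, at time $s$,
\begin{itemize}
\item $U_k\ge\sqrt\delta/R$, and all other gaps within the groups are at most $\delta^{2/3}$;
\item all displacements, including $Y'$, are at most $R\sqrt\delta$ in absolute value.
\end{itemize}
For small $\delta$ these events are disjoint, and they have probability $O(\sqrt\delta)$. By (\ref{rho}), (\ref{two}) and (\ref{weak}), $\limsup_\delta\delta^{-1}\E[U_k(s);E_k^c]$ tends to $0$ as $R\to\infty$. By (\ref{persist}),
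\begin{equation}\label{upper}
\sum_k\E\big[|Y_j(\delta)-h(X_\delta)|;E_k\big]\le2\eta\delta+\E\rho+o(\delta).
\end{equation}

Condition on a state at time $s$ in $E_k$. By (W4), with probability $1-o(1)$ all gaps other than $U_k$ vanish at time $\delta$. In that case $X_\delta$ is a function of $\Xi^k_\delta$, and $Y_j(\delta)$ equals $Y_{k+1}(\delta)$ if $j>k$ and $Y_k(\delta)$ otherwise.

Until $U_k$ vanishes, $Y_k$, $Y_{k+1}$ and the coordinates of $Z$ are independent Brownian motions with bounded drifts. So, on the event that $U_k$ does not vanish in $[s,\delta]$, the transition kernel of $\Xi^k$ converges in total variation to $Q$ multiplied by the ratio of the initial gap to the final gap. The convergence is uniform on compact sets of starting points with positive gap, and the limit is continuous in total variation in the starting point. Since $|Y_{k+1}-h|+|Y_k-h|\ge U_k$, it follows that
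$$\liminf_{R\to\infty}\ \liminf_{\delta\to0}\ \delta^{-1}\E\big[|Y_j(\delta)-h(X_\delta)|;E_k\big]\ge\|\mu_k^+Q\wedge\mu_k^-Q\|.$$
Together with (\ref{rho}), (\ref{upper}) and lemma \ref{overlap}, this gives
\begin{equation}\label{min}\sum_k\min(\|\mu_k^+\|,\|\mu_k^-\|)\le C(x')\sqrt\eta.\end{equation}

\noindent{\em Step 4: the rule.} Let $S=\{k:\|\mu_k^+\|\ge\|\mu_k^-\|\}$ and
$$A=A_1\cup\bigcup_{k\in S}(A_{k+1}\setminus A_k).$$
Apply (\ref{P}) to the integer valued function $F^A-F^{A_1}-\sum_{k\in S}(F^{A_{k+1}}-F^{A_k})$. It shows that $\E|Y^A-Y_1-\sum_{k\in S}U_k|(s)=o(\delta)$. On the other hand $Y_j=Y_1+\sum_{k<j}U_k$. So (\ref{rho}) and (\ref{min}) give
$$\E|Y'(s)-Y^A(s)|\le(C(x')\sqrt\eta+o(1))\,\delta.$$
By lemma \ref{mart}, we may replace $s$ by $\delta/4$. \qed

\noindent{\bf Proof of proposition \ref{key}.} We may assume that $J$ lies in one component of $M'$, and we start $X'$ in that component. The measure $\int_0^1{\rm law}(X'_s)ds$ has a positive density there. After removing from $J$ a set of measure at most $\eta/2$, this density is bounded below on $J$, all points of $J$ are regular, and $C(x')$ is bounded on $J$.

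Apply lemma \ref{mesh} with a sufficiently small parameter $\eta_1$. By lemma \ref{rule} and dominated convergence, the $ds\otimes\P$ measure of the set where $X'_s\in J$, $X'$ rides, $d_\delta\le\eta_1\delta$ and $\min_{A\in\cA_0}\Delta_{\delta/4}>\eta$ tends to $0$. The proposition follows. \qed

\section{Classification of the noises.}
\noindent{\bf Proof of necessity in theorem \ref{main}.} The conditions on the lengths follow from proposition \ref{length}. We first construct an isometry from $\cA'$ to $\cA$.

Enumerate $\cA'_c=\{A'_i,\ i\ge1\}$, fix an interval $J\subset M'$ with $0<|J|\le1$, and put $\eta_{il}=2^{-i-l-2}|J|$ for $i,l\ge1$. Proposition \ref{key}, applied to $A'_i$ and $\eta_{il}$, gives a finite set $\cA_{il}$. Since $\sum\eta_{il}\le|J|/4$, there are $\delta_k\to0$ and $x'_k\in J$ such that
$$\min_{A\in\cA_{il}}\Delta_{\delta_k}(x'_k;A'_i,A)\le\eta_{il}\qquad\hbox{for }i,l\le k.$$
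Along a diagonal subsequence, the sign $\sigma(x'_k)$ and each minimizer $A_{il}$ are eventually constant. Replacing $(\beta,\nu)$ by its mirror image if necessary, we take this sign to be $+1$. (The map $A\mapsto\{q:1-q\notin A\}$ is an isometry onto the space $\cA$ of the mirror image, and it reverses drifts.)

Comparing means, and using (W2) with the triangle inequality in $L^1$, we get
$$|\beta(A_{il})-\beta'(A'_i)|\le\eta_{il},$$
$$|2\Pi(A_{il}\triangle A_{i'l'})-2\Pi'(A'_i\triangle A'_{i'})|\le\eta_{il}+\eta_{i'l'}.$$
So $\iota(A'_i)=\lim_lA_{il}$ exists, and $\iota$ extends to an isometry $\cA'\to\cA$ with $\beta\circ\iota=\beta'$.

If the joining is an isomorphism, $f$ is a measure preserving bijection mod $0$, and proposition \ref{key} also holds with $K$ and $K'$ exchanged. We can then impose the corresponding conditions at $f(x'_k)$ as well, since they exclude another set of measure at most $|J|/4$. It follows that every $A\in\cA_c$ is a limit of elements $\iota(A'_i)$. As $\cA'$ is complete, $\iota$ is onto.

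It remains to derive a morphism from $\iota$. The identity
$$4\Pi(A\setminus B)=2\Pi(A\triangle B)+\beta(A)-\beta(B)$$
shows that
\begin{equation}\label{diff}\Pi(\iota A'\setminus\iota B')=\Pi'(A'\setminus B').\end{equation}
Hence the sets $T_a=\iota([a,1))$ decrease with $a$ and are left continuous in measure. Let $\p(q)$ be the supremum of the rational $a\in(0,1)$ such that $q\in T_a$, with $\sup\emptyset=0$. Then $\{\p\ge a\}=T_a$ almost everywhere, and (\ref{diff}) gives $(\p_*\Pi)|_{(0,1)}=\Pi'$. Consequently $\p-1_{T_{1/2}}$ is $\Pi$-integrable, and
$$\beta^\circ+2\int(\p-q)\,d\Pi=\beta(T_{1/2})+2\int\big(q-1_{[1/2,1)}(q)\big)\Pi'(dq)=\beta'^\circ.$$
So $\p$ is a morphism, which proves (i).

For $A'\in\cA'$, apply (\ref{diff}) to $A'$ and the sets $[a,1)$, in both orders. We find that on $(0,1)$ the image of $1_{\iota A'}\Pi$ under $\p$ is $1_{A'}\Pi'$. Letting $a$ tend to $0$ and to $1$, we also find that $\iota A'$ avoids $\{\p=0\}$ and contains $\{\p=1\}$. Thus $\iota A'=\p^{-1}(A'\cup\{1\})$.

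Every set of finite $\Pi$-measure is the difference of two members of $\cA$. If $\iota$ is onto, such a set is therefore of the form $\p^{-1}(B)$, with $B\subset(0,1)$, up to a null set. So $\p\in(0,1)$ almost everywhere and $\p$ generates the Borel $\sigma$-field mod $0$. Hence $\p$ is invertible, which proves (ii). \qed

\begin{corollary}
\begin{description}
\item[(a)] Two Brownian sticky flows, with parameters $\tau,\tau'\in(0,1)$, on circles of lengths $\ell$ and $\ell'$, have isomorphic noises if and only if $\ell=\ell'$. Neither noise is a factor of the noise of a web.
\item[(b)] The noise of the Brownian sticky flow on a circle of length $\ell$ has as a factor the noise of every flow $(M',\beta',\nu')$ with $|M'|\le\ell$.
\item[(c)] Two webs have isomorphic noises if and only if $|M|=|M'|$ and $|\beta|=|\beta'|$.
\item[(d)] Among the noises of the flows $(M,0,b\,\delta_{1/2})$, $b>0$, carried by Brownian nets, none is a factor of another.
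\item[(e)] There are two non-isomorphic black noises, each of which is a factor of the other.
\end{description}
\end{corollary}
\prf If $\nu=b\,dq$, then $\Pi=b\,dz$ in the coordinate $z=\log\frac q{1-q}$. So
$$\p(q)=\frac{q^\gamma}{q^\gamma+(1-q)^\gamma},\qquad\gamma=\frac b{b'},$$
is an invertible morphism from $(0,b\,dq)$ to $(0,b'dq)$; the drift condition holds by symmetry. For a web $\Pi=0$, and a morphism then forces $\Pi'=0$. This gives (a).

For (b), let $\p$ be a nondecreasing function of $z$ which sends $b\,dz$ to $\Pi'$ on $(0,1)$. Translating it by $u$ in the variable $z$ changes $\int(\p-q)d\Pi$ by $bu$, so any drift can be obtained.

Assertion (c) is immediate, and (d) holds because an atom cannot be split.

For (e), take $\nu=dq$ and $\nu'=dq+\delta_{1/2}$ on the same circle, with zero drifts. There is a morphism from $\nu$ to $\nu'$ by (b). In the other direction, send the atom to $1$ and translate the diffuse part in the variable $z$ to correct the drift. No morphism is invertible, since only $\Pi'$ has an atom. The first noise is black by \cite{black}, and hence so is its factor. \qed

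\begin{remark}{\em
The construction of section 2 lets us cut $M$ into intervals and glue them in any order without changing the noise. In particular, for fixed $(\beta,\nu)$, the product of the noises on circles of lengths $\ell$ and $\ell'$ is isomorphic to the noise on a circle of length $\ell+\ell'$. Similarly, lemma \ref{meas} with $Z=\{0\}$ shows that the noise of any flow $(\RR,\beta,\nu)$ is generated by the two independent flows on the half-lines obtained by killing at $0$. This factorization in space is conjectured in \cite{boolean} for the coalescing and sticky flows, and was proved in \cite{ef} for the coalescing flow.}
\end{remark}

\end{document}
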